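\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{proposition}[Theorem]{Proposition}
\newtheorem{corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Stable Recovery of Sparse Trigonometric Polynomials from an Almost Optimal Number of Random Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A trigonometric polynomial with $M$ non-zero coefficients among $D$ possible frequencies can be recovered stably from random samples by Basis Pursuit (BP). It has been conjectured that $O(M\log D)$ samples serve all such polynomials at once. We prove this up to a factor $(\log\log D)^8$, for the torus of any dimension and for the discrete Fourier transform of any length. For the restricted isometry property we show that an extra factor $(\log M)^{8/9}+(\log\log D)^8$ is enough. If $M=D^a$ with $0<a<1$, the best previous bound for both problems was $O(M\log^2D)$. That order is optimal for Walsh matrices, and our proof goes below it by using the additive structure of the frequencies.
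\end{abstract}

\section{Introduction}

Cand\`es, Romberg and Tao \cite{CRT} showed that $\ell_1$-minimization recovers sparse vectors from noisy measurements whenever the measurement matrix has small restricted isometry constants. These constants were estimated for random rows of the discrete Fourier matrix in \cite{CT,RV}. Rauhut \cite{Ra} treated samples of a trigonometric polynomial at arbitrary random points of the cube and deduced stability of BP. He conjectured that $O(M\log(D/\epsilon))$ samples are enough for failure probability $\epsilon$; see also \cite{RV}.

Since then the logarithmic factors have been reduced several times. Most recently, Burstein, Iosevich and Krause \cite{BIK} reached $O(M\log M\log(2eD/M))$. All these arguments apply also to Walsh matrices, for which that many samples are necessary \cite{BLLMR}. Further progress therefore has to distinguish the trigonometric system from the Walsh system.

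In this article we show that $O(M\log D\,(\log\log D)^8)$ random samples suffice for uniform stable recovery by BP. We also obtain a smaller improvement for the restricted isometry constants themselves, which carries over to Orthogonal Matching Pursuit (OMP).

Section 2 introduces the setting and reviews earlier bounds. Section 3 states the main results, and Section 4 their consequence for OMP. Section 5 derives the main theorem from a proposition on level sets, which is proved in Section 6. Section 7 discusses what remains open.

\section{Prior Work and Problem Statement}

Let $\Gamma\subset\Z^d$ have $D$ elements, and let $\Pi_\Gamma$ be the span of the functions $e_k(x)=e^{ik\cdot x}$, $k\in\Gamma$. As in \cite{Ra}, the sampling points $X=(x_1,\dots,x_N)$ are independent and uniformly distributed on a group $G$, which is
\begin{itemize}
\item[(1)] the torus $[0,2\pi)^d$ (continuous model), or
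\item[(2)] the grid $\frac{2\pi}{q}\Z_q^d$ (discrete model). Here $\Gamma\subset\Z_q^d$, and frequencies are added modulo $q$.
\end{itemize}
Let $\F_X$ be the $N\times D$ matrix with entries $e_k(x_j)$. The restricted isometry constant $\delta_M$ of $N^{-1/2}\F_X$ is the supremum of $|N^{-1}\|\F_Xc\|_2^2-1|$ over unit vectors $c$ with at most $M$ non-zero entries. Given $y=\F_Xc+\eta$ with $\|\eta\|_2\le\sigma$, BP solves
\begin{equation}\label{BP}
\min\|c'\|_1\quad\text{subject to}\quad\|\F_Xc'-y\|_2\le\sigma .
\end{equation}
The stability result of \cite{Ra} rests on the following estimate.

\begin{Theorem}[{\cite[Theorem 3.2]{Ra}}]
In both models $\delta_M\le\delta$ with probability at least $1-\epsilon$ if
$N/\log N\ge C\delta^{-2}M\log^2(M)\log(D)\log(\epsilon^{-1})$.
\end{Theorem}

For fixed $\delta$ and $\epsilon$, the bound for discrete Fourier matrices was lowered to the order $M\log^3M\log D$ in \cite{CGV}, $M\log M\log^2D$ in \cite{Bo14}, and $M\log^2M\log D$ in \cite{HR}. The last bound holds for general bounded orthonormal systems, and hence in model (1); see \cite{BDJR}. The strongest earlier result known to us is the following.

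\begin{Theorem}[\cite{BIK}]\label{thm:BIK}
Consider a $D\times D$ matrix with orthogonal columns and entries of modulus one, and let $0<\delta<1/4$, $b>0$. Choose $N$ distinct rows at random, where
\[
C_{\delta,b}\,M\log(2M)\log(2eD/M)\le N\le D/2 .
\]
Then the normalized submatrix satisfies $\delta_M\le\delta$ with probability at least $1-CD^{-b}$.
\end{Theorem}

In the other direction, uniform stable recovery requires $N\ge cM\log(eD/M)$ for every matrix \cite[Chapter 11]{FR}. For random rows of the Walsh matrix ($q=2$, $D=2^d$) it requires $N\ge cM\log M\log(D/M)$, provided $M$ and $D/M$ exceed a fixed power of $\log D$ \cite{BLLMR}. Our question is whether the factor $\log M$ is also needed on the torus and on cyclic groups.

Throughout, $C$ denotes a constant that may change from line to line. In model (1) constants do not depend on $d$ or $\Gamma$. In model (2) they may depend on $d$, but not on $q$ or $\Gamma$. The Walsh example shows that some dependence on $d$ is unavoidable there.

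\section{Basis Pursuit}

Our main result covers all vectors with $\|c\|_1\le\sqrt M\|c\|_2$, and in particular all $M$-sparse vectors.

\begin{Theorem}\label{thm:main}
Let $D\ge16$, $2\le M\le D$ and $\delta,\epsilon\in(0,1)$. Choose $X$ according to model (1) or (2).
\begin{itemize}
\item[(a)] If
\begin{equation}\label{conda}
N\ge C_\delta M\big[(\log\log D)^8\log D+\log(\epsilon^{-1})\big],
\end{equation}
then with probability at least $1-\epsilon$
\[
N^{-1}\|\F_Xc\|_2^2\ge(1-\delta)\|c\|_2^2\quad\text{for all $c$ with }\|c\|_1\le\sqrt M\|c\|_2 .
\]
\item[(b)] If
\begin{equation}\label{condb}
N\ge C_\delta M\Big[\big((\log M)^{8/9}+(\log\log D)^8\big)\log D+\log(\epsilon^{-1})\Big],
\end{equation}
then with probability at least $1-\epsilon$ all these vectors satisfy
\[
(1-\delta)\|c\|_2^2\le N^{-1}\|\F_Xc\|_2^2\le(1+\delta)\|c\|_2^2 .
\]
In particular, $\delta_M\le\delta$.
\end{itemize}
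\end{Theorem}

Stability of BP needs only the lower estimate.

\begin{corollary}\label{cor:BP}
Let $D,M,\epsilon$ and $X$ be as above, and assume
\[
N\ge CM\big[(\log\log D)^8\log D+\log(\epsilon^{-1})\big].
\]
Then with probability at least $1-\epsilon$, for every $c\in\C^\Gamma$ and every $y=\F_Xc+\eta$ with $\|\eta\|_2\le\sigma$, each solution $c^\#$ of \eqref{BP} satisfies
\[
\|c^\#-c\|_2\le2\sqrt2\,\frac{\sigma}{\sqrt N}+\frac{\|c-c_M\|_1}{\sqrt M}.
\]
Here $c_M$ retains the $M$ entries of $c$ of largest modulus.
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(a)] Corollary \ref{cor:BP} proves the bound $O(M\log(D/\epsilon))$ conjectured in \cite[Remark 3.1(b)]{Ra} up to the factor $(\log\log D)^8$. For $M\le D^a$ with fixed $a<1$, no measurement matrix can do better by more than this factor.
\item[(b)] For $M=D^a$, Theorem \ref{thm:BIK} needs the order $M\log^2D$. We need $M(\log D)^{1+o(1)}$ samples for BP and $O(M(\log D)^{17/9})$ for $\delta_M\le\delta$.
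\item[(c)] More generally, both bounds are of smaller order than that of Theorem \ref{thm:BIK} when $M\le D^a$ and $\log M/(\log\log D)^8\to\infty$. We claim no improvement for very small $M$, for $M$ close to $D$, or in the dependence on $\delta$.
\end{itemize}
\end{remark}

\section{Orthogonal Matching Pursuit}

Zhang \cite{Zh} showed that OMP is stable under a restricted isometry condition if it may perform more than $M$ iterations. In the form given in \cite[Theorem 6.25]{FR}, his result implies the following. If $\delta_{26M}\le1/7$, then for all $c$ and all $\|\eta\|_2\le\sigma$ the output $\tilde c$ after $24M$ iterations satisfies
\begin{equation}\label{OMP}
\|\tilde c-c\|_2\le C\sigma/\sqrt N+C\|c-c_M\|_1/\sqrt M .
\end{equation}
Theorem \ref{thm:main}(b), applied with sparsity $\min\{26M,D\}$, therefore gives the next statement.

\begin{corollary}
Under \eqref{condb}, with a suitable constant in place of $C_\delta$, estimate \eqref{OMP} holds for all $c$ and all $\|\eta\|_2\le\sigma$ with probability at least $1-\epsilon$.
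\end{corollary}

\section{Proof of Theorem \ref{thm:main}}

As in \cite{Bo14,HR,BIK}, we split a polynomial according to the size of its values and count approximations at each level. In \cite{BIK} an approximation is specified by a list of sampling points, and the factor $\log M$ is the number of bits needed to name one of them. The new step is to enclose the level sets beforehand in moderately larger sets, which we call containers. A point inside a container can be named with far fewer bits.

\subsection{Containers}

Let $\mu$ be the uniform probability measure on $G$. Norms of functions and Fourier coefficients $\hat h(k)$ refer to $\mu$. We write $\nu(h)=\int h\,d\nu$ for a measure $\nu$, and
\[
P_Bh=\sum_{k\in B}\hat h(k)e_k,\qquad\Omega=\{1,-1,i,-i\}.
\]
The proof uses $D$ only as an upper bound for $|\Gamma|$ and $M$. At the expense of $C_\delta$ we may thus assume that $D$ is sufficiently large in terms of $\delta$. Fix $u\in[\log\log D,\log D]$ and put
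\[
L=e^u,\qquad\ell=\lceil\log_2M\rceil,\qquad\lambda_l=2^{-l}M\quad(1\le l\le\ell).
\]
Then $u$ is large, $\log D\le L\le D$, $\ell\le2L$ and $\frac12<\lambda_\ell\le1$. From now on $f$ denotes a polynomial with
\begin{equation}\label{class}
f\in\Pi_\Gamma,\qquad\|f\|_2=1,\qquad\|\hat f\|_1\le\sqrt M .
\end{equation}

A \emph{description} of $f$ is a sequence of binary strings $w_1,\dots,w_\ell$, and its \emph{cost} is $\sum_l\lambda_l|w_l|$. An object is \emph{known at level $l$} if it is obtained from the concatenation $w_1\cdots w_l$ by a rule that does not depend on $f$. If $b_l$ is the length of this concatenation, then $\sum_l\lambda_lb_l$ is at most twice the cost. A list of $t$ items from a known set of size $D^C$ takes $C(t+1)\log D$ bits, including an end marker.

\begin{proposition}\label{prop}
Every $f$ as in \eqref{class} has a description of cost at most $Cu^8M\log D$ which makes a measurable set $F_l\subset G$ known at each level $l$, such that $F_\ell=G$ and
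\[
\lambda_l\,\mu(F_l)\le e^{Cu^7},\qquad
\lambda_l\,\mu\big(\{|f|^2>\lambda_l\}\setminus F_l\big)\le L^{-2}.
\]
\end{proposition}

We postpone the proof to Section \ref{sec:prop}.

\subsection{Entropic descent}

If $\|\hat h\|_1\le\sqrt M$, splitting real and imaginary parts gives weights $p_h\ge0$ with
\begin{equation}\label{weights}
\hat h(k)=2\sqrt M\sum_{z\in\Omega}z\,p_h(k,z),\qquad
\sum_{z\in\Omega}p_h(k,z)\le|\hat h(k)|/\sqrt M .
\end{equation}
The next lemma is the entropic descent of \cite{BIK}, adapted to a frequency set that grows with the level.

\begin{lemma}\label{lem:descent}
Let $H\ge1$ and $\alpha>0$. Let $B_1\subset\dots\subset B_\ell\subset\Gamma$ with $|B_\ell|\le HM$, and let $Y_1,\dots,Y_\ell\subset G$ be finite. Assume $\|\hat h\|_1\le\sqrt M$ and $\|h\|_2^2\le H$. Then there are multisets of $t_l$ elements of $Y_l\times\Omega$ and polynomials $\tilde h_l\in\Pi_\Gamma$ with
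\[
|\tilde h_l-P_{B_l}h|\le\alpha\sqrt{\lambda_l}\ \text{ on }Y_l,\qquad
\sum_l\lambda_lt_l\le16\alpha^{-2}M\log(10H^2).
\]
Apart from the parameters, $\tilde h_l$ depends only on $B_1,\dots,B_l$ and the first $l$ multisets.
\end{lemma}

\begin{proof}
On $B_\ell\times\Omega$ put $p=p_h$ and $\varrho=1/(8HM)$. Complete both to probability vectors by one additional point $*$. Then $\varrho(*)\ge1/2$, and the relative entropy satisfies
\[
\sum p\log(p/\varrho)\le\log\sum p^2/\varrho\le\log(2+8H^2).
\]
We run through the levels in increasing order of $l$, without resetting $\varrho$. At level $l$ let $\phi_y(k,z)=ze_k(y)1_{B_l}(k)$ and $\phi_y(*)=0$. Then $P_{B_l}h(y)=2\sqrt M\,\E_p\phi_y$, and the current approximation is $\tilde h(y)=2\sqrt M\,\E_\varrho\phi_y$.

Suppose the required bound fails at $y\in Y_l$. For some $z\in\Omega$ the function $\xi=\Re(\bar z\phi_y)$ then satisfies
\[
\E_p\xi-\E_\varrho\xi\ge\gamma:=\alpha\sqrt{\lambda_l/(8M)}.
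\]
Record $(y,z)$ and replace $\varrho$ by $\varrho e^{\gamma\xi}/\E_\varrho e^{\gamma\xi}$. Since $|\xi|\le1$, Hoeffding's lemma shows that the relative entropy drops by $\gamma\E_p\xi-\log\E_\varrho e^{\gamma\xi}\ge\gamma^2/2$. As it stays non-negative, the bound on $\sum\lambda_lt_l$ follows.

Let $\tilde h_l$ be the approximation when no violation is left at level $l$. The updates commute. Up to normalization they do not change the weights outside $B_l\times\Omega$, whose initial total is determined by $|B_l|$. This gives the last assertion.
\end{proof}

\subsection{From containers to samples}

For part (a) take $u=\log\log D$. For part (b) take $u=\max\{\log\log D,(\log M)^{1/9}\}$. In both cases
\begin{equation}\label{Nu}
N\ge C_\delta M\big(u^8\log D+\log(\epsilon^{-1})\big).
\end{equation}
Let $\alpha$ be a small constant multiple of $\delta$, and put $n=\lceil\sqrt L\rceil$.

We generate $X$ as follows. Take an $N\times n$ array $W$ of independent uniform points, and select one entry from each row uniformly and independently. The remaining entries form a uniform sample $X'$ independent of $X$. The three empirical measures satisfy
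\begin{equation}\label{emp}
\mu_W=\tfrac1n\mu_X+(1-\tfrac1n)\mu_{X'} .
\end{equation}

\emph{Two approximations.} We extend the description from Proposition \ref{prop} in two different ways. The rules for reading the extensions may use $W$, but not the selection. Both come from Lemma \ref{lem:descent} with $h=f$, $B_l=\Gamma$ and $H=D$.

For the first extension let $Y_l$ consist of the entries of $W$ in $F_l$, and call the approximations $\tilde f_l$. Define
\[
\chi_l=1_{F_l}\min\big\{(|\tilde f_l|-\alpha\sqrt{\lambda_l})_+^2,\,4\lambda_l\big\},\qquad
\varphi_l=\max_{j\le l}\chi_j-\max_{j<l}\chi_j,
\]
where an empty maximum is zero. Then $\varphi_l$ is known at level $l$ and has values in $[0,4\lambda_l]$. Put $\varphi=\sum_l\varphi_l=\max_l\chi_l$.

For the second extension let $Y_l$ consist of all entries, use $1/5$ in place of $\alpha$, and call the approximations $f^*_l$. Define
\[
V_l=\{|f_l^*|>\tfrac65\sqrt{\lambda_l}\}\setminus F_l,\quad
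\Psi=4\sum_l\lambda_l1_{V_l},\quad
\Psi_0=4\sum_l\lambda_l1_{\{|f|^2>\lambda_l\}\setminus F_l}.
\]
At every entry of $W$ we have
\begin{equation}\label{sandwich}
\Psi\le\Psi_0,\qquad(1-8\alpha)|f|^2-8\alpha-\Psi\le\varphi\le|f|^2 .
\end{equation}
Only the lower bound on $\varphi$ needs an argument. For an entry $x$, let $l$ be the first index with $|f(x)|^2>2\lambda_l$, or $l=\ell$ if there is none. Then $|f(x)|^2\le4\lambda_l$ and $\lambda_l\le|f(x)|^2+1$. If $x\notin F_l$, then $l<\ell$ and $x\in V_l$, so $|f(x)|^2\le\Psi(x)$. If $x\in F_l$, then
\[
\chi_l(x)\ge(|f(x)|-2\alpha\sqrt{\lambda_l})_+^2\ge|f(x)|^2-8\alpha\lambda_l .
\]

\emph{A good event.} Put $a_l=l+\log(20/\epsilon)$. Fix a level $l$ and a string of length $b$. According to whether the string specifies $F_l$, $\varphi_l$ or $V_l$, consider the inequality
\begin{align}
nN\mu_W(F_l)&\le2nN\mu(F_l)+b+a_l,\label{E1}\\
|\mu_X(\varphi_l)-\mu_W(\varphi_l)|&\le\alpha\mu_W(\varphi_l)+C\lambda_l(b+a_l)/(\alpha N),\label{E2}\\
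(\log n-1)\,\mu_X(V_l)&\le n\mu_{X'}(V_l)+(b+a_l)/N.\label{E3}
\end{align}
Each fails with probability at most $e^{-b-a_l}$. For \eqref{E1} this is Chernoff's bound. For \eqref{E2} it is Bernstein's inequality conditionally on $W$. For \eqref{E3} use \eqref{emp} and apply Markov's inequality to
\[
\E\big[n^{N\mu_X(V_l)}\mid W\big]\le\exp\big(nN\mu_W(V_l)\big).
\]
(The gain of a logarithm from such a Poisson tail is familiar from \cite{Bo89}.) There are $2^b$ strings of length $b$. Hence the event $\mathcal G$ that all these inequalities hold has probability at least $1-\epsilon/2$.

\emph{Costs.} There are at most $\binom{m+t}{t}\le(e(1+m/t))^t$ multisets of size $t\ge1$ in a set of size $m$. Moreover, $1+m/t\le(1+\Theta)(1+m/(\Theta t))$. Thus for every $\Theta\ge2$ a multiset and its size can be specified by $C(1+t\log\Theta+m/\Theta)$ bits.

Assume that $\mathcal G$ occurs. For the first extension we bound $m$ by \eqref{E1} and take $\Theta=L^3e^{Cu^7}$, with the constant from Proposition \ref{prop}. The total cost, with $\sum\lambda_la_l$ added, is at most
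\[
C\alpha^{-2}u^8M\log D+CM\log(\epsilon^{-1})+CN/L\le\alpha^2N
\]
by \eqref{Nu}. Summing \eqref{E2} over $l$ gives
\begin{equation}\label{phi}
|\mu_X(\varphi)-\mu_W(\varphi)|\le\alpha\mu_W(\varphi)+C\alpha .
\end{equation}
For the second extension $m\le4nN$, and we take $\Theta=LM$. In part (b) we have $\log M\le u^9$. The total cost, with $\sum\lambda_la_l$ added, is then at most $Cu^9M\log D+CN\le\alpha uN$. Since $\log n\ge u/2$, inequality \eqref{E3} yields
\begin{equation}\label{Psi}
\mu_X(\Psi)\le n\mu_{X'}(\Psi_0)+C\alpha\qquad\text{in part (b)}.
\end{equation}

\emph{Conclusion.} Fix $X$ for which the assertion fails, and a polynomial $f$ as in \eqref{class} that witnesses the failure. We have $\mu(|f|^4)\le M$ and $\mu(\Psi_0)\le8/L$. By the inequalities of Chebyshev and Markov, with conditional probability at least $1/2$,
\begin{equation}\label{ghost}
|\mu_{X'}(|f|^2)-1|\le\alpha,\qquad\mu_{X'}(\Psi_0)\le32/L .
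\end{equation}
Suppose that \eqref{ghost} and $\mathcal G$ both occur. Then $|\mu_{X'}(\varphi)-1|\le C\alpha$ by \eqref{sandwich}, and hence $|\mu_X(\varphi)-1|\le C\alpha$ by \eqref{emp} and \eqref{phi}. Now \eqref{sandwich} gives $\mu_X(|f|^2)\ge1-C\alpha$. In part (b), \eqref{sandwich} and \eqref{Psi} also give $\mu_X(|f|^2)\le1+C\alpha$. For $C\alpha\le\delta$ this contradicts the choice of $f$.

Thus, given any bad $X$, the event $\mathcal G$ fails with probability at least $1/2$. It follows that $X$ is bad with probability at most $\epsilon$. \qed

\subsection{Proof of Corollary \ref{cor:BP}}

Apply Theorem \ref{thm:main}(a) with $\delta=1/2$ and sparsity $\min\{16M,D\}$. The error $v=c^\#-c$ satisfies $\|\F_Xv\|_2\le2\sigma$. If $\|v\|_1\le4\sqrt M\|v\|_2$, the theorem gives $\|v\|_2\le2\sqrt2\sigma/\sqrt N$. Otherwise, $\|c^\#\|_1\le\|c\|_1$ and the triangle inequality give
\[
4\sqrt M\|v\|_2<\|v\|_1\le2\sqrt M\|v\|_2+2\|c-c_M\|_1,
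\]
so that $\|v\|_2\le\|c-c_M\|_1/\sqrt M$. \qed

\section{Proof of Proposition \ref{prop}}\label{sec:prop}

Only the levels $l<\ell$ need to be treated. We fix
\[
\theta=L^{-3},\qquad\tau=L^{-200},\qquad K_0=L^{1010},\qquad r=\lceil\log D\rceil\le2L .
\]
A level is \emph{high} if $\lambda_l>M/K_0$, and \emph{low} otherwise. There are at most $Cu$ high levels, and we handle them by a Freiman-type theorem. At the low levels we first describe a set of frequencies that accounts for the large values of $f$. We then split off its additively structured part and treat the rest by a cubic estimator.

We often use Hoeffding's inequality in the following form. An average of $s$ independent complex variables bounded by $b$ deviates from its mean by more than $t$ with probability at most $4\exp(-st^2/(4b^2))$.

\subsection{A finite reference set}

Let $\Gamma'=\Gamma\cup(\Gamma+\Gamma)\cup(\Gamma-\Gamma)$, so that $|\Gamma'|\le3D^2$.

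\begin{lemma}\label{lem:Y}
There is a multiset $Y$ of at most $D^C$ points of $G$ whose empirical measure $\mu_Y$ has the following properties.
\begin{itemize}
\item[(i)] $|\mu_Y(|h|>t)-\mu(|h|>t)|\le D^{-10}$ for all $h\in\Pi_{\Gamma'}$ and $t\ge0$.
\item[(ii)] $\sum_{k\in\Gamma}|\mu_Y(w\bar e_k)|^2\le2\mu_Y(|w|^2)$ for all functions $w$ on $Y$.
\item[(iii)] Let $Q\subset\Gamma'$, let $t\ge1$ be an integer, and let $w$ be a function on $G$ with $|w|\le D$ and $\|w\|_1\le1$. Then there is a polynomial $\tilde w$, determined by $Q$ and $t$ elements of $Y\times\Omega$, with $\|\tilde w-P_Qw\|_2\le4\sqrt{|Q|/t}$.
\end{itemize}
\end{lemma}

\begin{proof}
The functions $|h|^2-t^2$ lie in a real vector space of dimension at most $9D^4$, so their positivity sets have VC dimension at most $9D^4$. For a class of VC dimension $v$, the expected uniform error of the empirical measure of $s$ random points is at most $C\sqrt{v/s}$ \cite[Section 8.3]{Ve}. This proves (i).

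Integrating (i) and using $\|h\|_\infty^2\le3D^2\|h\|_2^2$ gives $\mu_Y(|h|^2)\le2\|h\|_2^2$. Duality gives (ii).

For (iii) let $h\in\Pi_Q$ and $b=\max_Y|h|$. By (i), $\|h\|_\infty^2\le3D^2(b^2+D^{-10}\|h\|_\infty^2)$, whence $\|h\|_\infty\le2Db$. Using (i) again, $|\langle h,w\rangle|\le b+2D^{-8}b\le2b$. By the separation theorem, $P_Qw$ lies in the convex hull of the polynomials
\[
4z\sum_{k\in Q}\overline{e_k(y)}\,e_k,\qquad(y,z)\in Y\times\Omega .
\]
They have norm $4\sqrt{|Q|}$. An average of $t$ independent draws from this convex combination has mean square error at most $16|Q|/t$ (Maurey's argument).
\end{proof}

We fix such a $Y$. It turns a small known spectrum into containers.

\begin{lemma}\label{lem:known}
Let $h,B_l,H$ be as in Lemma \ref{lem:descent}, with $H$ fixed and $B_l$ known at level $l$. At a cost of $CM\log(2H)\log D$ one can make sets $F_l$ known at level $l$ with
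\[
\lambda_l\mu(F_l)\le CH,\qquad
\mu\big(\{|P_{B_l}h|>\sqrt{\lambda_l}/4\}\setminus F_l\big)\le D^{-10}.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:descent} with $Y_l=Y$ and $\alpha=1/16$, and put $F_l=\{|\tilde h_l|>\sqrt{\lambda_l}/8\}$. By Lemma \ref{lem:Y}(i), $|\tilde h_l-P_{B_l}h|\le\sqrt{\lambda_l}/16$ outside a set of measure $D^{-10}$. This gives the second estimate, and with Chebyshev's inequality the first.
\end{proof}

\subsection{The high levels}

We need three results on a finite non-empty subset $S$ of an abelian group. Let $J\ge2$, and let $E(S)$ be the number of solutions of $k_1+k_2=k_3+k_4$ in $S$.
\begin{itemize}
\item \emph{Balog--Szemer\'edi--Gowers} \cite[Section 2.5]{TV}. If $E(S)\ge|S|^3/J$, then some $S'\subset S$ has $|S'|\ge J^{-C}|S|$ and $|S'+S'|\le J^C|S'|$.
\item \emph{Pl\"unnecke--Ruzsa} \cite[Section 6.5]{TV}. If $|S+S|\le J|S|$, then the iterated sumsets satisfy $|aS-bS|\le J^{a+b}|S|$.
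\item \emph{Sanders} \cite[Theorem 1.1]{Sa}. If $|S+S|\le J|S|$, then $2S-2S$ contains a proper coset progression
\begin{equation}\label{prog}
U=U_0+\Big\{\sum_{a=1}^{\rho}n_av_a:\ |n_a|\le N_a\Big\}
\end{equation}
with $\rho\le C\log^6(2J)$ and $|U|\ge\exp(-C\log^7(2J))|S|$. Here $U_0$ is a finite subgroup, and proper means that all the displayed sums are distinct.
\end{itemize}

\begin{lemma}\label{lem:freiman}
One can write $f=f_0+\sum_{j\ge1}f_j$, with finitely many terms of disjoint spectra, such that $\|f_0\|_4^4\le\theta M/K_0$ and the following holds for $j\ge1$. We have $\|\hat f_j\|_1\ge e^{-Cu^7}\sqrt M$, and the spectrum of $f_j$ lies in a set of size at most $e^{Cu}M$ that can be specified by $Cu^6\log D$ bits.
\end{lemma}

\begin{proof}
Put $\kappa=\theta/(256K_0)$. Let $h$ be the part of $f$ not yet removed, and suppose $\|h\|_4>4(\kappa M)^{1/4}$. Let
\[
S=\{k:\ \kappa\le\sqrt M|\hat h(k)|\le1/\kappa\}.
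\]
The smaller coefficients have squared $\ell_2$-norm at most $\kappa$, and the larger ones have $\ell_1$-norm at most $\kappa\sqrt M$. Since $\|g\|_4^4\le\|\hat g\|_1^2\|g\|_2^2$, each of these two parts has $L^4$-norm at most $(\kappa M)^{1/4}$. Therefore
\[
\kappa M\le\|P_Sh\|_4^4\le\kappa^{-4}M^{-2}E(S).
\]
As $|S|\le M/\kappa$ and $E(S)\le|S|^3$, we get $E(S)\ge\kappa^8|S|^3$ and $|S|\ge\kappa^2M$.

The three quoted results give $S'\subset S$ with $|3S'-2S'|\le e^{Cu}|S'|$ and a progression $U\subset2S'-2S'$ with $\rho\le Cu^6$ and $e^{-Cu^7}M\le|U|\le e^{Cu}M$. Since
\[
\sum_{k\in3S'-2S'}|S'\cap(k+U)|=|S'||U|,
\]
some translate $k+U$ contains at least $e^{-Cu^7}M$ elements of $S$. We remove $P_{k+U}h$ as the next $f_j$ and repeat.

It remains to specify $k+U$. We have $k\in3\Gamma-2\Gamma$, and we may assume that all $N_a$ in \eqref{prog} are positive integers. Then $U_0$ and the $v_a$ lie in $2\Gamma-2\Gamma$, and $N_a\le D^4$ by properness. The subgroup $U_0$ is trivial in model (1) and is generated by $d$ elements in model (2). Hence $Cu^6\log D$ bits suffice.
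\end{proof}

The count of the subgroups $U_0$ is the only step in the paper that fails for the Walsh system.

Fix a high level $l$ and write $\lambda=\lambda_l$. Let $\zeta$ equal $\sqrt Mf_j/\|\hat f_j\|_1$ with probability $\|\hat f_j\|_1/\sqrt M$ for $j\ge1$, and zero otherwise. Then $|\zeta|\le\sqrt M$ and $\E\zeta=f-f_0$. Let $h$ be the average of $\lceil Cu2^l\rceil$ independent copies of $\zeta$.

At each point, $|h-(f-f_0)|>\sqrt\lambda/4$ has probability at most $\theta$. The set $\{|f|^2>\lambda\}$ has measure at most $1/\lambda$. So for some realization this deviation occurs only on a part of it of measure at most $\theta/\lambda$. Also $\mu(|f_0|>\sqrt\lambda/2)\le16\theta/\lambda$ by the $L^4$-bound. Consequently
\[
\lambda\,\mu\big(|f|^2>\lambda,\ |h|\le\sqrt\lambda/4\big)\le17\theta .
\]
We have $\|\hat h\|_1\le\sqrt M$ and $\|h\|_2\le e^{Cu^7}$. With $Cu^72^l\log D$ bits we specify a set $B\subset\Gamma$ of size at most $e^{Cu}M$ that contains the spectrum of $h$. Apply Lemma \ref{lem:known} with $H=e^{Cu^7}$, using the empty frequency set before level $l$ and $B$ from then on. This yields $F_l$ as required in Proposition \ref{prop}.

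The cost is $Cu^7M\log D$ for one high level, and $Cu^8M\log D$ for all of them.

\subsection{Selecting frequencies at the low levels}

In the rest of this section all levels are low. Put $p(k)=|\hat f(k)|/\sqrt M$, so that $\|p\|_1\le1$ and $\|p\|_2\le M^{-1/2}$. For $A\subset\Gamma$ and any frequency $j$ define
\[
\pi_A^\pm(j)=\sum_kp(k)1_A(j\pm k).
\]
These functions are bounded by one and vanish outside $\Gamma'$.

\begin{lemma}\label{lem:sieve}
At a cost of $CuM\log D$ one can make increasing sets $A_l\subset\Gamma$ known at level $l$ such that
\begin{equation}\label{resid}
\lambda_l\,\mu\big(|f-P_{A_l}f|>\sqrt{\lambda_l}/2\big)\le2\theta .
\end{equation}
Moreover, $\bigcup_lA_l\subset A^\sharp\cup R$, where $|A^\sharp|\le L^4M$ and $\pi_R^\pm\le\tau$ everywhere. The sets $A^\sharp$ and $R$ need not be known.
\end{lemma}

\begin{proof}
\emph{The process.} Let $T=\lceil128\log(8e^3/\tau)\rceil\le Cu$. Start with $A=\emptyset$ and run through the levels. At level $l$ consider the set $\{|f-P_Af|>\sqrt{\lambda_l}/2\}$. If its $\mu_Y$-measure is at most $\theta/\lambda_l$, put $A_l=A$ and pass to the next level. Then \eqref{resid} holds by Lemma \ref{lem:Y}(i).

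Otherwise perform a step, say the $t$-th overall, and write $\lambda(t)=\lambda_l$. Let $\nu_t$ be $\mu_Y$ conditioned on that set, and draw $y_t$ from $\nu_t$. Choose $z_t\in\Omega$ with $\Re\,\bar z_t(f-P_Af)(y_t)\ge\sqrt{\lambda(t)}/3$, and put
\[
\Delta_t(k)=\sqrt{\lambda(t)}\,z_t\overline{e_k(y_t)},\qquad S_t=\Delta_1+\dots+\Delta_t .
\]
Add to $A$ all $k\in\Gamma$ with $|S_t(k)|>T\sqrt M$, and test again at the same level.

Let $t(k)\le\infty$ be the step at which $k$ enters $A$. Then $|S_t(k)|\le(T+1)\sqrt M$ for $t\le t(k)$. After any number $s$ of steps,
\[
\frac13\sum_{t\le s}\lambda(t)\le\Re\sum_k\hat f(k)\,\overline{S_{\min\{s,t(k)\}}(k)}\le(T+1)M .
\]
Hence the number of steps is bounded, and for every realization
\begin{equation}\label{budget}
\sum_t\lambda(t)\le6TM .
\end{equation}
The lists of the pairs $(y_t,z_t)$ determine the $A_l$ at the stated cost.

\emph{The drift.} Let $m_t(k)$ be the conditional expectation of $\Delta_t(k)$ given the earlier steps. The density of $\nu_t$ has squared $L^2(\mu_Y)$-norm at most $\lambda(t)/\theta$. By Lemma \ref{lem:Y}(ii), $\|m_t\|_{\ell_2(\Gamma)}\le\lambda(t)\sqrt{2/\theta}$. In view of \eqref{budget}, the set
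\[
A^\sharp=\Big\{k\in\Gamma:\ \sum_t|m_t(k)|>T\sqrt M/2\Big\}
\]
has at most $288M/\theta\le L^4M$ elements. Let $R=\bigcup_lA_l\setminus A^\sharp$. Then
\begin{equation}\label{mart}
\Big|\sum_{t\le t(k)}(\Delta_t-m_t)(k)\Big|>T\sqrt M/2\qquad(k\in R).
\end{equation}
It remains to show that $\pi_R^\pm\le\tau$ with positive probability.

\emph{Linked frequencies.} For $k,k'\in\Gamma$ put $V(k,k')=\sum_t\lambda(t)|\nu_t(e_{k-k'})|$. Call $k$ and $k'$ linked if $V(k,k')>TM/r$. Lemma \ref{lem:Y}(ii), \eqref{budget} and $\lambda(t)\le M/K_0$ give
\[
\|V(\cdot,k')\|_{\ell_2(\Gamma)}\le6TM\sqrt{2M/(\theta K_0)} .
\]
By Cauchy--Schwarz, for every realization and every $k'$,
\begin{equation}\label{link}
\sum_{k\text{ linked to }k'}p(k)\le6r\sqrt{2/(\theta K_0)}\le\frac{\tau}{2r}.
\end{equation}

Fix $j$, a sign, and $k_1,\dots,k_r\in\Gamma$ such that all $j_a=j\pm k_a$ lie in $\Gamma$. Let $\mathcal E(k_1,\dots,k_r)$ be the event that all $j_a$ belong to $R$ and no pair $k_a,k_b$ with $a\ne b$ is linked. For $\omega\in\Omega^r$ the variables
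\[
\xi_t=\Re\sum_{a=1}^r\bar\omega_a1_{\{t\le t(j_a)\}}(\Delta_t-m_t)(j_a)
\]
are martingale differences, because the indicators are determined by the earlier steps. They satisfy $|\xi_t|\le2r\sqrt{M/K_0}\le\sqrt M$. The conditional variance of $\xi_t$ is at most $\lambda(t)\sum_{a,b}|\nu_t(e_{k_a-k_b})|$. On $\mathcal E$ these variances sum to at most $7rTM$, and by \eqref{mart} some $\omega$ gives $\sum_t\xi_t\ge rT\sqrt M/3$.

Freedman's inequality \cite{Fr} states that a martingale with increments bounded by $b$ reaches $x$, with total conditional variance at most $v$, with probability at most $\exp(-x^2/(2v+2bx/3))$. Hence
\[
\mathbb P\big(\mathcal E(k_1,\dots,k_r)\big)\le4^re^{-rT/128}.
\]
If $\pi_R^\pm(j)>\tau$, then choosing $k_1,\dots,k_r$ one after another and using \eqref{link} shows
\[
\sum_{k_1,\dots,k_r}p(k_1)\cdots p(k_r)\,1_{\mathcal E(k_1,\dots,k_r)}\ge(\tau/2)^r .
\]
By Markov's inequality this has probability at most $(8e^{-T/128}/\tau)^r\le D^{-3}$. At most $2D^2$ choices of $j$ and the sign are relevant, so a suitable realization exists.
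\end{proof}

\subsection{Removing the structured part}

\begin{lemma}\label{lem:popular}
At a cost of $CM\log D$ one can make increasing sets $B_l\subset A_l$ and sets $Q_l\subset\Gamma'$ known at level $l$ such that
\[
|B_l|\le L^{205}M,\qquad|Q_l|\le\tau^2M,\qquad
\pi^\pm_{A_l\setminus B_l}(j)\le4\tau\quad(j\notin Q_l).
\]
\end{lemma}

\begin{proof}
Start with $B=\emptyset$. At level $l$ repeat the following round, in which $A=A_l\setminus B$. By Hoeffding's inequality and a union bound, there is a list of $\lceil C\tau^{-2}\log D\rceil$ draws from $p$ (completed by a blank symbol) whose empirical versions $\tilde\pi^\pm$ of $\pi_A^\pm$ have error at most $\tau$ everywhere. Record this list and put
\[
Q=\{j:\ \max_\pm\tilde\pi^\pm(j)>3\tau\}.
\]
Then $\pi_A^\pm\le4\tau$ outside $Q$. If $|Q|\le\tau^2M$, put $B_l=B$ and $Q_l=Q$, and pass to the next level.

Suppose that $|Q|>\tau^2M$. Each $j\in Q$ has $\pi_A^\pm(j)>2\tau$ for some sign, and then $\pi^\pm_{A\cap A^\sharp}(j)>\tau$ by Lemma \ref{lem:sieve}. Summing over $j\in Q$, we find $k\in\Gamma$ and a sign with
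\[
|(Q\pm k)\cap A\cap A^\sharp|\ge\tau|Q|/2 .
\]
Record $k$ and the sign, and add $(Q\pm k)\cap A$ to $B$.

In each addition, the elements of $A^\sharp$ make up at least a fraction $\tau/2$ of the new elements, and there are at least $\tau^3M/2$ of them. Hence $|B|\le2L^4M/\tau$, and there are at most $\ell+2L^4\tau^{-3}\le3L^{604}$ rounds in total. Each takes at most $CL^{401}\log D$ bits, and $\lambda_l\le M/L^{1010}$. This proves the cost bound.
\end{proof}

\subsection{A cubic estimator}

Direct sampling of the coefficients needs about $2^l$ frequencies to see values of size $\sqrt{\lambda_l}$. Summed over the levels, this would bring back the factor $\log M$. We use fewer frequencies, multiply three independent estimates, and project onto $A_l\setminus B_l$. The projection removes most of the noise.

\begin{lemma}\label{lem:cubic}
Let $A=A_l\setminus B_l$, $\lambda=\lambda_l$ and $K=2^l$. With $CKL^{-1}\log D$ further bits one can specify a set $F$ with
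\[
\lambda\mu(F)\le L^{129},\qquad
\lambda\,\mu\big(\{|P_Af|>\sqrt\lambda/4\}\setminus F\big)\le256\theta .
\]
\end{lemma}

\begin{proof}
Put $Q=Q_l$, $g=\lambda^{-1/2}P_Af$ and $m=\lambda\mu$. In this proof $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(m)$. Thus $\|g\|\le1$, $|g|^2\le K\le D$ and $m(G)\le D$.

With the weights \eqref{weights}, let $\zeta$ equal $2\sqrt Kze_k$ with probability $p_{P_Af}(k,z)$, and zero otherwise. Then $\E\zeta=g$, and the frequency $k$ occurs with probability at most $p(k)$. We enlarge $F$ in steps, and always write
\[
\psi=1-1_F,\qquad I_4=\int\psi|g|^4\,dm,\qquad I_6=\int\psi|g|^6\,dm .
\]
We stop as soon as $I_4\le\theta$, which implies the second assertion.

\emph{The initial set.} Let $t_0=L^{3/2}/3$. Since $4e^{-L^2/144}\le D^{-10}$, Hoeffding's inequality gives an average $Z$ of $\lceil K/L\rceil$ copies of $\zeta$ with $m(|Z-g|>t_0)\le D^{-9}$. Start with $F=\{|Z|>2t_0\}$. Outside the exceptional set, $|g|>t_0$ on $F$ and $|g|\le L^{3/2}$ off $F$. Therefore
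\[
m(F)\le1,\qquad I_4\le L^4,\qquad I_6\le L^7 .
\]

\emph{How a step makes progress.} Let $w$ satisfy $\|w\|\le L^4$ and $\int|w|\,dm\le L^4$. Let $P$ be an orthogonal projection with $\|Pw\|\ge\beta$, where $0<\beta\le1$. Put $\kappa=\beta^2/(8L^4)$, and suppose we know a function
\begin{equation}\label{approx}
\tilde w=Pw+a+b,\qquad\|a\|\le\kappa,\quad\sup|b|\le\kappa .
\end{equation}
We claim that $F'=\{|\tilde w|>2\kappa\}$ satisfies
\begin{equation}\label{progress}
m(F')\le256L^{16}\beta^{-4},\qquad\|w1_{F'}\|\ge\beta/4 .
\end{equation}
Indeed, $v=Pw+a$ has $\|v\|\le2\|Pw\|\le2L^4$. Moreover, $|v|>\kappa$ on $F'$ and $|v|\le3\kappa$ off $F'$. The first estimate is now Chebyshev's inequality. The second follows from
\[
\|Pw\|^2=\langle v-a,w\rangle\le4\kappa L^4+\|v\|\,\|w1_{F'}\|
\le\tfrac12\beta^2+2\|Pw\|\,\|w1_{F'}\| .
\]

Each step replaces $F$ by $F\cup F'$, for one of the following choices.
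\begin{itemize}
\item[(I)] If $\|P_Qw\|\ge L^{-18}$ for $w=\psi|g|^2$ or for $w=\psi g^2$, use this $w$ with $P=P_Q$ and $\beta=L^{-18}$.
\item[(II)] Otherwise use $w=\psi|g|^2g$, $P=P_A$ and $\beta=\theta$. This is admissible since $\|P_Aw\|\ge\langle w,g\rangle=I_4>\theta$.
\end{itemize}
The norm conditions on $w$ follow from the bounds on $\|g\|$, $I_4$ and $I_6$. By \eqref{progress}, a step of type (I) lowers $I_4$ by at least $L^{-36}/16$, and a step of type (II) lowers $I_6$ by at least $L^{-6}/16$. So there are at most $16L^{40}$ and $16L^{13}$ such steps, respectively. They add at most $256L^{88}$ and $256L^{28}$ each to $m(F)$. Hence $m(F)\le L^{129}$ at all times. It remains to produce \eqref{approx} with few bits.

\emph{Type (I).} Apply Lemma \ref{lem:Y}(iii) to $\lambda w$ with $t=\lceil\tau K\rceil$, and divide by $\lambda$. The error in $L^2(m)$ is at most $4\sqrt{|Q|/(\lambda t)}\le4\sqrt\tau\le\kappa$. This gives \eqref{approx} with $b=0$. All steps of this type together take $CL^{40}\tau K\log D$ bits.

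\emph{Type (II).} Here $\kappa=L^{-10}/8$. Let $Z_1,Z_2,Z_3$ be independent averages of $s=\lceil K/L^{15}\rceil$ copies of $\zeta$, and put
\[
\tilde w=P_A(\psi Z_1\overline{Z_2}Z_3).
\]
Since $A$ and $\psi$ are known, $Cs\log D$ bits specify $\tilde w$. All steps of this type together take $CKL^{-2}\log D$ bits. We show that some realization satisfies \eqref{approx}.

Write $Z_\nu=g+\xi_\nu$ and expand. The term without any $\xi_\nu$ is $P_Aw$. For a fixed function $h$, independence gives
\begin{equation}\label{var}
\E\|P_A(h\xi_\nu)\|^2\le\frac{4K}{s}\sum_kp(k)\|P_A(he_k)\|^2
\le4L^{15}\lambda\sum_j|\hat h(j)|^2\pi_A^+(j).
\end{equation}
The same holds for $\bar\xi_\nu$ with $e_{-k}$ and $\pi_A^-$. In the terms with one noise factor, $h$ is $\psi|g|^2$ or $\psi g^2$. By Lemma \ref{lem:popular}, and because (I) does not apply, each of them has mean square norm at most
\[
4L^{15}\big(4\tau\|h\|^2+\|P_Qh\|^2\big)\le CL^{-21}.
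\]

For all $j$ and all choices of signs, Lemma \ref{lem:popular} also gives
\begin{equation}\label{two}
\sum_{k,k'}p(k)p(k')1_A(j\pm k\pm k')\le4\tau+\|p\|_2\sqrt{|Q|}\le5\tau .
\end{equation}
Apply the first inequality of \eqref{var} to one noise factor after another, and then use \eqref{two}. If $\Xi$ is a product of $n\in\{2,3\}$ of the factors $\xi_1,\bar\xi_2,\xi_3$, we obtain
\[
\E\|P_A(h\Xi)\|^2\le5\tau(4L^{15})^n\|h\|^2 .
\]
In the terms with two noise factors $\|h\|\le1$, so their mean square norms are at most $CL^{-170}$. The term with three noise factors is
\[
b_0-P_A(1_F\xi_1\bar\xi_2\xi_3),\qquad b_0=P_A(\xi_1\bar\xi_2\xi_3).
\]
Its second part has mean square norm at most $C\tau L^{45}m(F)\le CL^{-26}$.

The function $b_0$ may be large in $L^2(m)$, so we estimate it pointwise. Let $J$ count the triples of non-zero copies of $\zeta$, one from each $Z_\nu$, whose frequencies satisfy $k-k'+k''\in A$. Symmetrize each of the three averages, and apply Khintchine's inequality (with Minkowski's inequality) to each family of signs. For every $x$ this gives
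\[
\big(\E|b_0(x)|^{2r}\big)^{1/(2r)}\le Cr^{3/2}K^{3/2}s^{-3}\,(\E J^r)^{1/(2r)} .
\]
Split the $s^3$ index triples into the $s^2$ families $\{(n,n+n_1,n+n_2):n\in\Z_s\}$. Within one family the triples are independent. Their contribution to $J$ is therefore binomial, with mean at most $5\tau s$ by \eqref{two}. The $L^r$-norm of a binomial variable is at most its mean plus $r$. Hence $(\E J^r)^{1/r}\le s^2(5\tau s+r)\le6\tau s^3$, where we used $K\ge K_0$. It follows that
\[
\big(\E|b_0(x)|^{2r}\big)^{1/(2r)}\le Cr^{3/2}L^{45/2}\sqrt\tau\le CL^{-76}\le\kappa/L .
\]
Consequently $\E\|b_01_{\{|b_0|>\kappa\}}\|^2\le D\kappa^2L^{-2r}\le L^{-21}$.

Put $b=b_01_{\{|b_0|\le\kappa\}}$ and $a=\tilde w-P_Aw-b$. The estimates above give $\E\|a\|^2\le CL^{-21}\le\kappa^2$, so some realization satisfies \eqref{approx}.
\end{proof}

\subsection{Completion of the proof}

At a low level write
\[
f=(f-P_{A_l}f)+P_{B_l}f+P_{A_l\setminus B_l}f .
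\]
Let $F_l$ be the union of the set from Lemma \ref{lem:cubic} and the set from Lemma \ref{lem:known}. The latter lemma is applied once for all low levels, with $h=f$ and $H=L^{205}$; we put $B_l=\emptyset$ at high levels and $B_\ell=B_{\ell-1}$. Then $\lambda_l\mu(F_l)\le CL^{205}$.

If $|f(x)|>\sqrt{\lambda_l}$, then in modulus the first summand exceeds $\sqrt{\lambda_l}/2$ or one of the others exceeds $\sqrt{\lambda_l}/4$. Hence
\[
\lambda_l\,\mu\big(\{|f|^2>\lambda_l\}\setminus F_l\big)\le2\theta+D^{-9}+256\theta\le L^{-2}.
\]
Lemmas \ref{lem:known}, \ref{lem:sieve} and \ref{lem:popular} together cost $CuM\log D$. The applications of Lemma \ref{lem:cubic} cost $C\ell L^{-1}M\log D\le CM\log D$. Adding the cost of the high levels proves Proposition \ref{prop}. \qed

\section{Discussion}

For $M=D^a$ we have determined the number of random samples needed for uniform stable recovery up to a power of $\log\log D$. In this range the torus and the cyclic groups need strictly fewer samples than the Walsh system, both for BP and for the restricted isometry property. Green \cite{Gr} found a similar difference between $\Z_q$ and $\Z_2^d$ for cliques in random Cayley graphs, also by counting sets with small sumset. The alternation between points and frequencies at the low levels was suggested by message passing for hidden cliques \cite{DM}.

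The conjectured bound $O(M\log D)$ itself remains open. The exponent $8$ comes from the high levels and the bounds in Sanders' theorem. The low levels cost only one factor $\log\log D$.

For the upper restricted isometry estimate the remaining gap is larger. The containers miss a small part of the energy. A lower bound can ignore this part, whereas an upper bound must exclude that many samples fall into it. Balancing the two costs $u^8$ and $(\log M)/u$ leads to the exponent $8/9$.

Finally, our constants are very large, so the results concern the order of growth and do not give usable sample sizes.

\end{document}
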